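\documentclass[11pt, leqno]{article}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[thm]{Remark}
\newcommand{\Cr}{{\rm Cr}}
\newcommand{\re}{{\rm Re}\,}

\title{An Eyring-Kramers formula in all degrees for\\ non-self-adjoint Witten Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponentially small eigenvalues, on forms of every degree, of Witten Laplacians built from nonsymmetric bilinear forms. This extends a theorem of Le Peutrec-Nier-Viterbo to irreversible diffusions and to Bismut's hypoelliptic Laplacian at any fixed friction, with explicit prefactors and complete asymptotic expansions. As a consequence, the hypoelliptic Hodge theorem holds at low temperature for every Morse potential. We also show that, without a potential, it fails on hyperbolic surfaces for infinitely many values of the friction.
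\end{abstract}

\section{Introduction}\label{s1}

Let $V$ be a Morse function on a closed Riemannian manifold $Q$. In \cite{W}, Witten deformed the Hodge Laplacian by the weight $e^{-V/h}$ and found that, as $h\to0$, each critical point of index $k$ gives one small eigenvalue in degree $k$. Helffer and Sj\"ostrand \cite{HS} made this rigorous. On functions, these eigenvalues are transition rates of the overdamped Langevin dynamics at temperature $h$. Their prefactors are given by the Eyring-Kramers formula, proved in \cite{BGK} and \cite{HKN}. Le Peutrec, Nier and Viterbo \cite{LNV1,LNV2} extended the formula to all degrees, where the nonzero eigenvalues are indexed by the finite bars of the persistent homology of $V$.

Kramers \cite{K} himself considered a particle with inertia, subject to a friction $\gamma>0$. Bismut \cite{Bi} extended the generator of this dynamics to forms on $T^*Q$, as the Laplacian of a nonsymmetric bilinear form (see also \cite{TTK}). This hypoelliptic Laplacian is neither elliptic nor self-adjoint, and its analysis was developed by Bismut and Lebeau \cite{BL}. Elliptic operators of the same kind arise from irreversible diffusions with a Gibbs invariant measure. One is led to ask for the Eyring-Kramers formula of these operators in all degrees.

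Earlier results are of two kinds. On functions, sharp asymptotics are due to H\'erau, Hitrik and Sj\"ostrand \cite{HHS1,HHS2}, who also studied the harmonic approximation on forms, to Le Peutrec and Michel \cite{LM}, and to Bony, Le Peutrec and Michel \cite{BLM}. See \cite{LRS,WZ} for recent results on transition times. In all degrees, Nier, Sang and White \cite{NSW} compare the hypoelliptic Laplacian with the Witten Laplacian when the friction tends to infinity. Shen \cite{Sh} had earlier used a Witten deformation of the hypoelliptic Laplacian, with a metric adapted to $V$, to compute its torsion. To our knowledge, at fixed friction no prefactor has been obtained for the eigenvalues which do not come from functions, and the same is true for irreversible elliptic operators.

In this paper we solve the problem for both classes of operators and for every Morse function. Theorem \ref{t3.1} identifies the small eigenvalues, up to factors $1+O(h^\infty)$, with those of a self-adjoint Laplacian on the Thom-Smale complex. If the critical values are distinct, each finite bar, with endpoints $x,y$, gives the following eigenvalue of the hypoelliptic Laplacian:
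\begin{align}\label{1.1}
\frac{\kappa(x,y)^2}{2\pi}\,\frac{D_y}{D_x}\left|\frac{\det{\rm Hess}\,V(x)}{\det{\rm Hess}\,V(y)}\right|^{1/2}e^{-(V(y)-V(x))/h}\,\big(1+O(h)\big).
\end{align}
Here $\kappa(x,y)$ is a nonzero rational number determined by the Thom-Smale complex, and $D_c$ is the product of $\frac12(\sqrt{\gamma^2+4|\lambda|}-\gamma)$ over the negative eigenvalues $\lambda$ of ${\rm Hess}\,V(c)$. We keep $\gamma$ fixed and claim no uniformity as $\gamma\to0$ or $\gamma\to\infty$.

The method comes from the proof by Su and Zhang \cite[Section 4]{SZ} of the Burghelea-Haller conjecture \cite{BH}, which builds on Bismut-Zhang \cite{BZ1,BZ2}. Their idea is that the Witten deformation does not need a Hermitian structure. For the Laplacian of a bilinear form, the non-self-adjoint part does not prevent localization at the critical points. Integration over the unstable cells then identifies the small complex with the Thom-Smale complex, on which the bilinear form becomes asymptotically diagonal. Su and Zhang take the determinant of this comparison, and we extract the individual eigenvalues from it.

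In \cite{SZ} the non-self-adjoint part of the Dirac operator has order zero and vanishes near the critical points. Here the skew part of the Laplacian has order one, it changes the local model, and ellipticity may fail. We therefore need a new computation of the local model, a different localization argument, and a perturbation lemma with relative errors.

Section \ref{s2} introduces the analytic and combinatorial Laplacians. Section \ref{s3} states the main theorem and reduces it to three intermediate results, which are proved in Sections \ref{s4} to \ref{s6}. In Section \ref{s7} we derive (\ref{1.1}) and discuss the Hodge theorem.

\section{Laplacians associated to the de Rham and Thom-Smale complexes}\label{s2}

This section defines the two operators to be compared. We begin with the linear algebra used in the comparison.

\subsection{\normalsize Laplacians of a finite dimensional complex}

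Let $(C^*,\partial)$ be a cochain complex of Hermitian spaces, of finite total dimension $N$. Let $G$ be an endomorphism preserving the degree, with $\|G-1\|\le\epsilon<1$. Put $\partial^\#=G^{-1}\partial^*G$. The next lemma is a relative Bauer-Fike estimate (cf. \cite{EI}).

\begin{lemma}\label{t2.1}
There are $\epsilon_N,C_N>0$, depending only on $N$, with the following property. If $\epsilon\le\epsilon_N$, the eigenvalues $\lambda_j$ of $\partial\partial^\#+\partial^\#\partial$ and $\nu_j$ of $\partial\partial^*+\partial^*\partial$ on $C^k$, counted with algebraic multiplicity, can be labelled so that
\begin{align}\label{2.1}
|\lambda_j-\nu_j|\le C_N\,\epsilon\,\nu_j .
\end{align}
\end{lemma}

{\it Proof}. The products of $\partial\partial^\#$ and $\partial^\#\partial$ in either order vanish. Hence the nonzero eigenvalues of their sum on $C^k$ are those of $\partial^\#\partial$ on $C^k$ together with those of $\partial^\#\partial$ on $C^{k-1}$. With $D=\partial|_{C^k}$, it suffices to compare the nonzero eigenvalues of $G^{-1}D^*GD$ and $D^*D$.

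On $C^k\oplus C^{k+1}$, set ${\cal D}=D+D^*$ and $K=G^{-1}\oplus G$. The nonzero eigenvalues of $K{\cal D}$ are the two square roots of those of $G^{-1}D^*GD$. Let $K_t=1+t(K-1)$ for $0\le t\le1$. If $K_t{\cal D}u=\mu u$, then $({\cal D}-\mu)u=\mu(K_t^{-1}-1)u$. As ${\cal D}$ is self-adjoint,
$${\rm dist}(\mu,{\rm Spec}\,{\cal D})\le C\epsilon|\mu|.$$
For small $\epsilon$, either $\mu=0$ or $|\mu-s|\le2C\epsilon|s|$ for a nonzero eigenvalue $s$ of ${\cal D}$. These discs do not contain $0$. By continuity, the number of eigenvalues of $K_t{\cal D}$ in each connected component of their union is independent of $t$. A component consists of at most $N$ discs, which gives (\ref{2.1}). Q.E.D.

\subsection{\normalsize The Witten Laplacian of a bilinear form}

Let $X$ be a manifold of dimension $m$ with a smooth positive density $dv$, and let $f$ be a Morse function on $X$. Let $A$ be a smooth real nondegenerate bilinear form on $T^*X$, with transpose $A'$ and symmetric part $a$. Extend $A$ to $\Lambda^*T^*X$ by determinants, and then complex bilinearly. For $h>0$ set
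\begin{align}\label{2.2}
\langle u,v\rangle=\int_XA(u,v)\,e^{-f/h}\,dv .
\end{align}
Define differential operators $\delta,\delta'$ by requiring, on compactly supported forms,
\begin{align}\label{2.3}
\langle du,v\rangle=\langle u,\delta v\rangle,\qquad \langle u,dv\rangle=\langle\delta'u,v\rangle .
\end{align}
Their squares vanish. Put
\begin{align}\label{2.4}
L=h(d\delta+\delta d),\qquad L'=h(d\delta'+\delta'd).
\end{align}
Then $\langle L'u,v\rangle=\langle u,Lv\rangle$. Throughout, a prime denotes the object obtained on replacing $A$ by $A'$.

Let $Z$ be the vector field with $\zeta(Z)=A(df,\zeta)$ for all $\zeta\in T^*X$, and let $\delta_0$ be the operator $\delta$ for $f=0$. Since $A(df\wedge u,v)=A(u,i_Zv)$, we have $\delta=\delta_0+h^{-1}i_Z$. Therefore
\begin{align}\label{2.5}
L=h(d\delta_0+\delta_0d)+{\cal L}_Z ,
\end{align}
where ${\cal L}_Z$ is the Lie derivative. The principal part of $d\delta_0+\delta_0d$ is the scalar operator $-\sum a^{ij}\partial_i\partial_j$. We consider two cases.

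{\it The elliptic case.} Here $X$ is closed and $a$ is positive definite. We put $Q=X$ and give $X$ the metric dual to $a$.

{\it The hypoelliptic case.} Here $(Q,g)$ is a closed Riemannian manifold of dimension $n$, $V$ is a Morse function on $Q$, and $\gamma>0$. We take $X=T^*Q$ with the Liouville density and $f=V(q)+|p|^2/2$. In canonical coordinates,
\begin{align}\label{2.6}
A(\zeta,\eta)=\sum_i\big(\zeta_{q^i}\eta_{p_i}-\zeta_{p_i}\eta_{q^i}\big)+\gamma\sum_{i,j}g_{ij}(q)\,\zeta_{p_i}\eta_{p_j}.
\end{align}
Then $Z=-Y+\gamma{\bf p}$, where $Y$ is the Hamiltonian vector field of $f$ and ${\bf p}=\sum p_i\partial_{p_i}$. On functions, $-L$ generates the Langevin dynamics with friction $\gamma$ and temperature $h$. Up to a dilation of the fibres and a constant factor, $L$ is the hypoelliptic Laplacian of \cite{Bi} for the trivial line bundle with metric $e^{-V/h}$.

We identify $Q$ with the zero section and give $X$ the Sasaki metric, for which $A$ is bounded. The involution ${\mathfrak r}(q,p)=(q,-p)$ exchanges $A$ and $A'$. Hence $L'={\mathfrak r}^*L{\mathfrak r}^*$, and $\langle{\mathfrak r}^*u,v\rangle$ is a symmetric bilinear form.

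In both cases, $(\ ,\ )$ and $\|\ \|$ denote the Hermitian $L^2$ product and norm on forms, for the density $dv$. Set
\begin{align}\label{2.7}
P=e^{-f/2h}\,L\,e^{f/2h}.
\end{align}
The spectrum of $L$ means that of the closure of $P$ from the compactly supported smooth forms. We write ${\cal S}$ for the space of smooth forms in the elliptic case. In the hypoelliptic case, ${\cal S}$ consists of the smooth forms whose covariant derivatives of all orders decay faster than any power of $|p|$.

Let $\Cr\subset Q$ be the set of critical points of $f$, and let $k_c$ be the index of $c\in\Cr$. Let $H_c$ be the Hessian, with $\det H_c$ computed in a basis of unit $dv$-volume. Let $D_c$ be the modulus of the product of those eigenvalues of the linearization of $Z$ at $c$ which have negative real part.

In the hypoelliptic case the eigenvalues of this linearization are the roots of $\beta^2-\gamma\beta+\lambda=0$, where $\lambda$ runs through the eigenvalues of ${\rm Hess}\,V(c)$. Thus
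\begin{align}\label{2.8}
\det H_c=\det{\rm Hess}\,V(c),\qquad D_c=\prod_{\lambda<0}\frac{\sqrt{\gamma^2+4|\lambda|}-\gamma}{2}.
\end{align}

\subsection{\normalsize The weighted Thom-Smale complex}

Choose an auxiliary metric on $Q$ which is Euclidean in Morse charts of $f|_Q$, and whose gradient flow satisfies the Smale transversality condition. It has no relation to $A$. Orient the unstable cells $W^u(c)$ of the descending flow, and let $(C^*,\partial)$ be the Thom-Smale cochain complex. Its cochains are the complex functions on $\Cr$, graded by the index.

We use the following results of Laudenbach \cite{La}. Each $W^u(c)$ has finite volume, and its closure is obtained by adding cells of lower dimension. Moreover,
\begin{align}\label{2.9}
(Iu)(c)=\int_{W^u(c)}u
\end{align}
satisfies $Id=\partial I$ and identifies $H^*(Q,{\bf C})$ with $H^*(C^*,\partial)$. Note that $f\le f(c)$ on $W^u(c)$, and that $H_c$ is negative definite on $T_cW^u(c)$.

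Given weights $w_c>0$, put
\begin{align}\label{2.10}
(\alpha,\beta)_w=\sum_{c\in\Cr}w_c\,\alpha(c)\beta(c),\qquad \|\alpha\|_w^2=(\alpha,\bar\alpha)_w .
\end{align}
Since $\partial$ is real, its transpose $\partial^*$ for $(\ ,\ )_w$ is also its Hermitian adjoint.

\section{Comparison between the analytic and combinatorial eigenvalues}\label{s3}

We now state the main result and deduce it from three intermediate results. Everything applies to both cases of Section \ref{s2}.

\subsection{\normalsize An Eyring-Kramers theorem for bilinear forms}

\begin{thm}\label{t3.1}
There are $\beta_0>0$, $h_0>0$ and weights $w_c=w_c(h)>0$, with asymptotic expansions
\begin{align}\label{3.1}
w_c\sim(2\pi h)^{m/2-k_c}\,\frac{D_c}{|\det H_c|^{1/2}}\,e^{-f(c)/h}\Big(1+\sum_{j\ge1}a_{c,j}h^j\Big),
\end{align}
such that the following holds for $0<h\le h_0$. On $k$-forms, $L$ has exactly $\dim C^k$ eigenvalues $\lambda_j$ with $\re\lambda_j\le\beta_0$, counted with algebraic multiplicity. They can be labelled so that
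\begin{align}\label{3.2}
\lambda_j=\big(1+O(h^\infty)\big)\,\nu_j ,
\end{align}
where the $\nu_j$ are the eigenvalues of $h(\partial\partial^*+\partial^*\partial)$ on $C^k$ for these weights. In the hypoelliptic case the $\lambda_j$ are real and have no Jordan blocks.
\end{thm}

\begin{Rem}\label{t3.2}
No assumption is made on the critical values. By Lemma \ref{t2.1}, one may keep only the leading term in (\ref{3.1}), provided that $O(h^\infty)$ is replaced by $O(h)$ in (\ref{3.2}).
\end{Rem}

\subsection{\normalsize Three intermediate results}

The following statements hold for small $h$. They also hold with $A$ and $A'$ exchanged, since $A'$ is either elliptic or the image of $A$ by ${\mathfrak r}$.

\begin{thm}\label{t3.3}
For $c\in\Cr$ there are a real $k_c$-form $u_c$, supported in a fixed but arbitrarily small neighborhood of $c$, and a real number $\lambda_c=O(h)$, such that
\begin{align}\label{3.3}
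(P-\lambda_c)u_c=O(h^\infty)\ \text{ in every }C^N,\qquad \|u_c\|\asymp h^{m/4-k_c/2},
\end{align}
\begin{align}\label{3.4}
\int_{W^u(c)}e^{(f-f(c))/2h}u_c=1 .
\end{align}
The numbers
\begin{align}\label{3.5}
w_c=e^{-f(c)/h}\int_XA(u_c',u_c)\,dv
\end{align}
satisfy (\ref{3.1}).
\end{thm}

\begin{thm}\label{t3.4}
The operator $P$ has compact resolvent, and its generalized eigenforms belong to ${\cal S}$. There are a compact set $X_1\subset X$ and constants $C,N$ with the following property. If $|z|\le1$, $u\in L^2$ and $(P-z)u$ is smooth, then $u$ is smooth and
\begin{align}\label{3.6}
\sup_Q|u|\le Ch^{-N}\big(\|u\|+\|(P-z)u\|_{C^N(X_1)}\big).
\end{align}
\end{thm}

Define uniformly bounded linear forms on $L^2$ by
$$\ell_c(u)=\|u_c'\|^{-1}\int_XA(u_c',u)\,dv .$$

\begin{thm}\label{t3.5}
{\rm (Compare with \cite[Proposition 4.2]{SZ})} There are $\beta_0\in(0,1)$ and $C_1>0$ such that, for $\re z\le\beta_0$ and $u$ in the domain of $P$,
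\begin{align}\label{3.7}
\|u\|\le C_1\Big(\|(P-z)u\|+\sum_{c\in\Cr}|\ell_c(u)|\Big).
\end{align}
\end{thm}

\subsection{\normalsize Proof of Theorem \ref{t3.1}}

The transpose of $P$ for $\int A(\cdot,\cdot)\,dv$ is $P'$. By (\ref{3.3}) for $P'$,
\begin{align}\label{3.8}
|\ell_c(Pu)|\le Ch\|u\| .
\end{align}
Hence $|z||\ell_c(u)|\le C\|(P-z)u\|+Ch\|u\|$. Insert this in (\ref{3.7}). For every $r\in(0,\beta_0]$ we find $C_r,h_r>0$ such that
\begin{align}\label{3.9}
\|(P-z)^{-1}\|\le C_r\qquad\text{if }\ \re z\le\beta_0,\quad |z|\ge r,\quad h\le h_r .
\end{align}
Let $\Pi$ be the spectral projection for the eigenvalues with real part at most $\beta_0$. It is the integral of the resolvent over $|z|=r$, so that $\|P^j\Pi\|\le C_rr^{j+1}$ for $j\ge0$ and $h\le h_r$.

We first bound the rank of $\Pi$. Fix $r<1/C_1$, and then $j$ with $C_1^jC_rr^{j+1}\le1/2$. Suppose that $v\in{\rm Im}\,\Pi$ and that $\ell_c(v)=0$ for all $c$. Apply (\ref{3.7}), with $z=0$, to $v,Pv,\dots,P^{j-1}v$, and use (\ref{3.8}). This gives
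$$\|v\|\le C_1^j\|P^jv\|+O(h)\|v\|\le\big(\tfrac12+O(h)\big)\|v\| .$$
Thus $v=0$, and ${\rm rk}\,\Pi\le\#\Cr$.

Next, we have
$$\Pi u_c-u_c=\frac1{2\pi i}\int_{|z|=\beta_0}(z-P)^{-1}(P-\lambda_c)u_c\,\frac{dz}{z-\lambda_c}.$$
By (\ref{3.3}), (\ref{3.9}) and (\ref{3.6}),
\begin{align}\label{3.10}
\|\Pi u_c-u_c\|+\sup_Q|\Pi u_c-u_c|=O(h^\infty).
\end{align}
We take the supports of the $u_c$ to be disjoint. The $\Pi u_c$ are then linearly independent, so they form a basis of ${\rm Im}\,\Pi$. This proves the assertion on the number of eigenvalues.

Put ${\cal E}=e^{f/2h}\,{\rm Im}\,\Pi$, with basis
$$e_c=e^{(f-f(c))/2h}\,\Pi u_c ,$$
and define ${\cal E}',e_c'$ in the same way. The operators $d,\delta,\delta'$ preserve $e^{f/2h}{\cal S}$, because in the hypoelliptic case their coefficients are polynomial in $p$. By Theorem \ref{t3.4} and the commutation of $d,\delta$ with $L$, the space ${\cal E}$ is preserved by $d$ and $\delta$. Likewise ${\cal E}'$ is preserved by $d$. The identities (\ref{2.3}) hold on these spaces.

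From (\ref{3.5}) and (\ref{3.10}), for $b,c\in\Cr$,
\begin{align}\label{3.11}
\langle e_b',e_c\rangle=\sqrt{w_bw_c}\,\big(\delta_{bc}+O(h^\infty)\big).
\end{align}
If $b\neq c$ have the same index, then $c\notin\overline{W^u(b)}$, so we may assume that ${\rm supp}\,u_c$ does not meet $W^u(b)$. On $W^u(b)$, which has finite volume, we have $f\le f(b)$. Hence (\ref{3.4}) and (\ref{3.10}) give
\begin{align}\label{3.12}
(Ie_c)(b)=\delta_{bc}+O(h^\infty)\,e^{(f(b)-f(c))/2h}.
\end{align}
Let $1_c\in C^*$ be the indicator function of $c$. By (\ref{3.1}), formula (\ref{3.12}) says that
$$\|Ie_c-1_c\|_w=O(h^\infty)\|1_c\|_w .$$
The same holds for $e_c'$. It follows that $I$ restricts to isomorphisms of complexes $I_{\cal E}:{\cal E}\to C^*$ and $I_{{\cal E}'}:{\cal E}'\to C^*$. Define $G$ by
$$\big\langle I_{{\cal E}'}^{-1}\alpha,\,I_{\cal E}^{-1}\beta\big\rangle=(\alpha,G\beta)_w .$$
It preserves the degree. By (\ref{3.11}) and (\ref{3.12}), $\|G-1\|=O(h^\infty)$ in the operator norm associated to $\|\ \|_w$.

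By (\ref{2.3}), $I_{\cal E}$ transforms $\delta$ into $\partial^\#=G^{-1}\partial^*G$. So it transforms $L|_{\cal E}$ into $h(\partial\partial^\#+\partial^\#\partial)$, and (\ref{3.2}) follows from Lemma \ref{t2.1}.

In the hypoelliptic case ${\cal E}'={\mathfrak r}^*{\cal E}$ and $I{\mathfrak r}^*=I$. Since $\langle{\mathfrak r}^*u,v\rangle$ is real and symmetric, so is $G$. Being close to $1$, it defines a scalar product, for which $\partial^\#$ is the adjoint of $\partial$. Thus $L|_{\cal E}$ is self-adjoint for this scalar product. Q.E.D.

\section{Proof of Theorem \ref{t3.3}}\label{s4}

In this section we fix $c\in\Cr$ and write $k=k_c$, $H=H_c$. We use coordinates $x$ centered at $c$, with $dv=dx$ at $c$. In the hypoelliptic case these are the canonical coordinates over normal coordinates of $Q$.

\subsection{\normalsize The model operator}

In this subsection $A$ and $a$ are frozen at $c$, $f_c(x)=H(x,x)/2$, and $Z$ is replaced by its linearization. The operator $L$ of these data, with $h=1$, is
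$$L_c=-\sum a^{ij}\partial_i\partial_j+{\cal L}_Z .$$
The vector field $Z$ acts on linear forms by the matrix $HA$. Therefore
\begin{align}\label{4.1}
A(\eta,\zeta)=H^{-1}(\eta,Z\zeta),\qquad 2a(\eta,\zeta)=H^{-1}(\eta,Z\zeta)+H^{-1}(Z\eta,\zeta).
\end{align}
No nonzero $Z$-invariant space of linear forms lies in $\ker a$. This is clear in the elliptic case. In the hypoelliptic case $\ker a$ is spanned by the $q^i$, and $Zq^i=-p_i$.

We now use the classical inertia argument (cf. \cite{Wi}). If $\zeta$ were an eigenvector of $Z$ with imaginary eigenvalue, (\ref{4.1}) would give $a(\bar\zeta,\zeta)=0$, which is excluded. So the linear forms split as $F_+\oplus F_-$, according to the sign of the real part of the eigenvalues. For real nonzero $\zeta\in F_\pm$, (\ref{4.1}) gives
$$\pm H^{-1}(\zeta,\zeta)=2\int_0^\infty a\big(e^{\mp tZ}\zeta,e^{\mp tZ}\zeta\big)\,dt>0 .$$
Hence $\dim F_-=k$. Choose a basis $\xi_1,\dots,\xi_k$ of $F_-$ with $H^{-1}(\xi_i,\xi_j)=-\delta_{ij}$. Write $Z\xi_i=\sum_jB_{ij}\xi_j$, so that $\det B=(-1)^kD_c$, and put $\phi=\frac12\sum\xi_i^2$.

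The space $\ker\xi=\bigcap\ker\xi_i$ is the $H$-orthogonal complement of the negative $k$-plane $H^{-1}F_-$, on which $f_c=-\phi$. So $H$ is positive definite on $\ker\xi$, and $f_c=f_+-\phi$, where $f_+$ is the composition of $f_c$ with the $H$-orthogonal projection on $\ker\xi$. In particular
\begin{align}\label{4.2}
\tfrac12f_c+\phi=\tfrac12(f_++\phi)\quad\text{is positive definite.}
\end{align}
Also, $d\xi=d\xi_1\wedge\dots\wedge d\xi_k$ is nonzero on every $H$-negative $k$-plane. We choose the basis so that it is positive on $T_cW^u(c)$, and we set
\begin{align}\label{4.3}
\psi=(2\pi)^{-k/2}e^{-\phi}\,d\xi,\qquad\text{so that}\qquad\int_{T_cW^u(c)}\psi=1 .
\end{align}
(If $k=0$, we give the point $W^u(c)$ its positive orientation and take $\psi=1$.) Let ${\cal P}$ be the space of forms whose coefficients are polynomials times $e^{-\phi}$. Let $\beta_c>0$ be the smallest modulus of the real part of an eigenvalue of $Z$. It is the same for $A'$, as $HA$ and $HA'$ have the same eigenvalues.

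\begin{lemma}\label{t4.1}
The space ${\cal P}$ is an increasing union of finite dimensional $L_c$-invariant subspaces containing $\psi$. On each of them, $0$ is an algebraically simple eigenvalue with eigenvector $\psi$, and all other eigenvalues have real part at least $\beta_c$.
\end{lemma}

{\it Proof}. By (\ref{4.1}), $2a(\xi_i,\xi_j)=-B_{ij}-B_{ji}$. Hence $a(d\phi,d\phi)=-Z\phi$ and $\sum a^{ij}\partial_i\partial_j\phi=-{\rm Tr}\,B$. It follows that
$$e^\phi L_ce^{-\phi}=-\sum a^{ij}\partial_i\partial_j+\widetilde Z+({\cal B}-{\rm Tr}\,B),\qquad\widetilde Z=Z+2a(d\phi,\cdot).$$
Here $\widetilde Z$ acts on the coefficients, and ${\cal B}$ is the action of ${\cal L}_Z$ on constant forms.

The linear vector field $\widetilde Z$ equals $Z$ on $\ker\xi$, and $\widetilde Z\xi_i=-\sum_jB_{ji}\xi_j$. So all its eigenvalues have real part at least $\beta_c$. The eigenvalues of ${\cal B}$ are the sums of the subfamilies of the eigenvalues of $Z$. Thus ${\cal B}-{\rm Tr}\,B$ has the simple eigenvalue $0$, on $d\xi$, and its other eigenvalues have real part at least $\beta_c$. The second order term lowers the degree of polynomials, and so does not change the eigenvalues on polynomials of bounded degree. Q.E.D.

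\medskip
The following identity produces the prefactor. For $k=1$, related determinant identities appear in \cite{LM,BLM}.

\begin{lemma}\label{t4.2}
One has
\begin{align}\label{4.4}
\int_{{\bf R}^m}A(\psi',\psi)\,e^{-f_c}\,dx=(2\pi)^{m/2-k}\,\frac{D_c}{|\det H|^{1/2}} .
\end{align}
\end{lemma}

{\it Proof}. Put $S_{ij}=-H^{-1}(\xi_i',\xi_j)$. Then $\det S$ is the ratio $d\xi'/d\xi$ on the plane $H^{-1}F_-$. The $H$-negative $k$-planes form a connected set, on which this ratio never vanishes, and the ratio is positive on $T_cW^u(c)$. So $\det S>0$. By (\ref{4.1}), $A(\xi_i',\xi_j)=-\sum_lS_{il}B_{jl}$, whence
$$A(d\xi',d\xi)=D_c\det S .$$
The quadratic form $f_c+\phi'+\phi$ is positive definite, by (\ref{4.2}) for $A$ and $A'$. Its Hessian is $H+UU^t$, where $U$ has columns $\xi_1',\dots,\xi_k',\xi_1,\dots,\xi_k$. We have
$$\det(H+UU^t)=\det H\,\det(1+U^tH^{-1}U)=\det H\,\det\begin{pmatrix}0&-S\\-S^t&0\end{pmatrix}=|\det H|\,(\det S)^2 .$$
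In the Gaussian integral the factor $\det S$ cancels, and we get (\ref{4.4}). Q.E.D.

\subsection{\normalsize Construction of the forms $u_c$}

Substitute $x=\sqrt h\,y$ in (\ref{2.5}) and expand the coefficients. We get a formal series $\sum_{j\ge0}h^{j/2}L_j$ with $L_0=L_c$. Each $L_j$ has real polynomial coefficients, and so preserves ${\cal P}$. It multiplies by $(-1)^j$ the parity in $y$ of the coefficients of a form.

By Lemma \ref{t4.1}, ${\cal P}={\bf C}\psi\oplus L_c{\cal P}$, and $L_c$ is bijective on the second summand. Starting from $\psi_0=\psi$, we can therefore solve
$$L_c\psi_j=\sum_{i=1}^j(\mu_i-L_i)\psi_{j-i},\qquad j\ge1,$$
uniquely for real $\mu_j$ and real $k$-forms $\psi_j\in L_c{\cal P}$. Since $L_c$ preserves parity and $\psi$ is even, induction shows that $\psi_j$ has parity $(-1)^j$ and that $\mu_j=0$ for odd $j$.

Let $\chi$ be a cutoff with small support, equal to $1$ near $c$. By (\ref{4.2}), on its support we have $\frac12(f-f(c))+\phi\ge\epsilon|x|^2$ for some $\epsilon>0$. Let $\lambda_c$ and $\tilde u_c$ be Borel sums
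\begin{align}\label{4.5}
\lambda_c\sim\sum_{j\ge1}h^j\mu_{2j},\qquad \tilde u_c\sim\chi\,e^{-(f-f(c))/2h}\sum_{j\ge0}h^{j/2}\,\psi_j(x/\sqrt h),
\end{align}
where $\psi_j(x/\sqrt h)$ denotes the pull-back by $x\mapsto x/\sqrt h$. Taylor's formula and the Gaussian decay give (\ref{3.3}) for $\tilde u_c$.

Consider the integrals
$$\int_{W^u(c)}e^{(f-f(c))/2h}\tilde u_c,\qquad h^{k-m/2}\int_XA(\tilde u_c',\tilde u_c)\,dv .$$
In the first one only the local unstable disc contributes, and the exponential is at most $1$. After rescaling, both integrals have expansions in powers of $h^{1/2}$. The terms of odd order are integrals of odd functions and vanish. The leading terms are given by (\ref{4.3}) and (\ref{4.4}). Dividing $\tilde u_c$ by the first integral, we obtain $u_c$ with all the required properties. Q.E.D.

\section{Proof of Theorem \ref{t3.4}}\label{s5}

We first split $P$ into a self-adjoint part, a skew-adjoint part and a term of order zero, in the spirit of \cite[(4.11)]{SZ}.

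\subsection{\normalsize The elliptic case}

By (\ref{2.5}),
\begin{align}\label{5.1}
P=h\nabla^*\nabla+\frac{|df|^2}{4h}+\nabla_W+hM'\cdot\nabla+M ,
\end{align}
where $W=Z-a(df,\cdot)$ is a real vector field with $|W|\le C|df|$, and the tensors $M',M$ are uniformly bounded with their derivatives. In the coordinates $x=x_0+hy$, the operator $h(P-z)$ is uniformly elliptic, with coefficients bounded in $C^\infty$ on the unit ball. Theorem \ref{t3.4} then follows from standard elliptic theory.

The rest of this section concerns the hypoelliptic case.

\subsection{\normalsize A formula for the hypoelliptic Laplacian}

We derive the form of Bismut's Weitzenb\"ock formula \cite{Bi} that we need. The Levi-Civita connection splits the cotangent bundle of $X$ into two bundles pulled back from $Q$. They have the local frames $dq^i$ and $\theta_i=dp_i-\sum\Gamma_{ij}^lp_l\,dq^j$. Let $\nabla$ be the pulled back connection, $\nabla^v$ its vertical part, and $\Delta^v$ the fibrewise Laplacian.

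Let $A_0$ be the form (\ref{2.6}) with $\gamma=0$. Its operator $\delta_0$ is
$$\bar\delta=\sum_j\big(i_{\partial_{q^j}}\partial_{p_j}-i_{\partial_{p_j}}\partial_{q^j}\big),$$
which anticommutes with $d$. With ${\cal N}=-\gamma\sum g_{ij}\,dq^i\wedge i_{\partial_{p_j}}$, we have $A(u,v)=A_0(u,e^{\cal N}v)$. Hence $\delta_0=e^{-{\cal N}}\bar\delta e^{\cal N}$. Now
$$[\bar\delta,{\cal N}]=-\gamma\sum g_{ij}\,i_{\partial_{p_j}}\partial_{p_i}+R,\qquad R=-\sum i_{\partial_{p_j}}\frac{\partial{\cal N}}{\partial q^j}.$$
This operator commutes with ${\cal N}$, so that $\delta_0=\bar\delta+[\bar\delta,{\cal N}]$. As $R$ anticommutes with the $dq^j\wedge$, we get
$$d\delta_0+\delta_0d=-\gamma\sum g_{ij}\partial_{p_i}\partial_{p_j}+\sum M^i(q)\partial_{p_i}+M_1(q),\qquad M_1=\sum dq^j\wedge\frac{\partial R}{\partial q^j}.$$
The $M^i$ are linear in the first derivatives of $g$. Over the center of a normal chart they vanish, and $\theta_i=dp_i$. Thus globally $d\delta_0+\delta_0d=-\gamma\Delta^v+M_1$, where $M_1$ is pulled back from $Q$. It vanishes on one-forms, since $R$ contains two interior products.

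Let $N^v$ count the vertical degree. Then ${\cal L}_{\bf p}=\nabla_{\bf p}+N^v$. By the Jacobi equation, ${\cal L}_Y=\nabla_Y+{\cal J}$. Here ${\cal J}$ is the derivation given, over the center of a normal chart, by
\begin{align}\label{5.2}
{\cal J}dq^i=\theta_i,\qquad{\cal J}\theta_i=-\sum_j\big({\rm Hess}\,V+R^{TQ}(\cdot,p)p\big)_{ij}\,dq^j .
\end{align}
From (\ref{2.5}) we obtain
\begin{align}\label{5.3}
L=\gamma\big(-h\Delta^v+\nabla_{\bf p}+N^v\big)-\nabla_Y-{\cal J}+hM_1 .
\end{align}
Since $Yf=0$, this gives
\begin{align}\label{5.4}
P=\gamma\Big(-h\Delta^v+\frac{|p|^2}{4h}\Big)-\nabla_Y+M,\qquad|M|\le C(1+|p|^2),
\end{align}
with $M$ polynomial of degree at most two in $p$. The operator $\nabla_Y$ is skew-adjoint.

Let $u$ be smooth, and let $\rho$ be a real function of $f$ such that $\rho u$ has compact support. For small $h$, integration by parts in (\ref{5.4}) gives, with $C_0$ independent of $h$,
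\begin{align}\label{5.5}
\gamma h\|\nabla^v(\rho u)\|^2+\frac\gamma{8h}\big\||p|\rho u\big\|^2\le\re(Pu,\rho^2u)+C_0\|\rho u\|^2+\gamma h\big\||\nabla^v\rho|\,u\big\|^2 .
\end{align}
The formal $L^2$ adjoint $P^*$ has the form (\ref{5.4}) with $-Y$ and $M^*$ in place of $Y$ and $M$, so it satisfies the same inequality.

\subsection{\normalsize Hypoelliptic estimates}

On a ball in ${\bf R}_s\times{\bf R}^n_y\times{\bf R}^n_\eta$, consider systems
\begin{align}\label{5.6}
{\cal K}=\partial_s-\sum a_{ij}\partial_{\eta_i}\partial_{\eta_j}+b\cdot\partial_y+b'\cdot\partial_\eta+\mu .
\end{align}
The coefficients are bounded in $C^\infty$, $\mu$ is a matrix, and the other coefficients are real scalars. We assume that $(a_{ij})$ and $|\det(\partial b/\partial\eta)|$ have positive lower bounds. The bracket condition then holds uniformly.

We use H\"ormander's theorem \cite{H1}, \cite[Section 22.2]{H2} in the following form. The system ${\cal K}$ is hypoelliptic, and there is $\sigma>0$ such that, for concentric balls $B_1\Subset B_2$ and every $t\ge0$,
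\begin{align}\label{5.7}
\|w\|_{H^{t+\sigma}(B_1)}\le C\big(\|{\cal K}w\|_{H^t(B_2)}+\|w\|_{H^t(B_2)}\big).
\end{align}
The constant depends only on $t$, the balls and the above bounds. (The case of systems follows from the scalar case by moving $\mu w$ to the right hand side.) In the frame $(dq,\theta)$, the operator $\partial_s+P$ is of the form (\ref{5.6}).

\begin{lemma}\label{t5.1}
Let $x_0=(q_0,p_0)\in X$, $\Lambda=(1+|p_0|)/h$, and $U=\{(q,p):\big||p|-|p_0|\big|\le1\}$. For every $l$ there is $N$ such that, for smooth $u$ and $z$ in a bounded set,
\begin{align}\label{5.8}
|\nabla^lu(x_0)|\le C\Lambda^N\big(\|u\|_{L^2(U)}+\|(P-z)u\|_{C^N(U)}\big),
\end{align}
with $C$ independent of $x_0$ and $h$.
\end{lemma}

{\it Proof}. In a chart of a finite atlas of $Q$, and in the frame $(dq,\theta)$,
$$h^{-1}(P-z)=-\gamma\sum g_{ij}\partial_{p_i}\partial_{p_j}-h^{-1}g^{-1}(q)p\cdot\partial_q+\beta\cdot\partial_p+\mu .$$
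Near $x_0$, the scalar coefficients $\beta$, the matrix $\mu$ and all their derivatives are $O(\Lambda^2)$. Let $q(t)$ solve $\dot q=-h^{-1}g^{-1}(q)p_0$ with $q(0)=q_0$. Let $\epsilon=\epsilon_0\Lambda^{-2}$, with $\epsilon_0$ small and fixed, and set
$$t=\epsilon^2s,\qquad q=q(t)+h^{-1}\epsilon^3y,\qquad p=p_0+\epsilon\eta .$$
The unit ball in $(s,y,\eta)$ is mapped into ${\bf R}\times U$. The operator $\epsilon^2(\partial_t+h^{-1}(P-z))$ becomes
$$\partial_s-\gamma\sum g_{ij}\partial_{\eta_i}\partial_{\eta_j}-\Big(g^{-1}(q)\eta+\epsilon^{-1}\big(g^{-1}(q)-g^{-1}(q(t))\big)p_0\Big)\cdot\partial_y+\epsilon\beta\cdot\partial_\eta+\epsilon^2\mu .$$
The term containing $p_0$ is independent of $\eta$ and is $O(\epsilon^2\Lambda)$ in $C^\infty$. So this is an operator (\ref{5.6}) with uniform bounds. Apply (\ref{5.7}) repeatedly to $u$, viewed as independent of $t$, and use the Sobolev embedding. Returning to the original variables costs a power of $\Lambda$. Q.E.D.

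\medskip
Taking $p_0=0$ and $l=0$ gives (\ref{3.6}).

The remaining assertions concern a fixed small $h$, and we argue as in \cite[Chapter 5]{HN}. By (\ref{5.5}), $P+C_0$ is accretive. Suppose that $v\in L^2$ is orthogonal to the range of $P+C_0+1$. Then $(P^*+C_0+1)v=0$, so $v$ is smooth. Let $\chi\in C_c^\infty({\bf R})$ equal $1$ near $0$, and use (\ref{5.5}) for $P^*$ with $\rho=\chi(f/T)$. Since $|\nabla^v\rho|\le CT^{-1/2}$, we get $\|\rho v\|^2\le CT^{-1}\|v\|^2$, and so $v=0$. Thus the closure of $P+C_0+1$ is invertible. Its graph norm controls $\||p|u\|$ by (\ref{5.5}), and the local $H^\sigma$ norms by (\ref{5.7}). Hence the resolvent is compact.

Finally, let $u\in L^2$ with $(P-z)u\in{\cal S}$. Use (\ref{5.5}) with $\rho=(1+f-\min f)^{j/2}\chi(f/T)$ and let $T\to\infty$. We find that $|p|^ju\in L^2$ implies $|p|^{j+1}u\in L^2$. So $|p|^ju\in L^2$ for all $j$, and $u\in{\cal S}$ by Lemma \ref{t5.1}. By induction, all generalized eigenforms lie in ${\cal S}$. Q.E.D.

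\section{Proof of Theorem \ref{t3.5}}\label{s6}

Choose $0<\beta_0<1$ with $\beta_0<\beta_c$ for all $c$. It suffices to consider compactly supported smooth forms. If the theorem fails, there are sequences $h\to0$, $z=z_h$ and $u=u_h$ with
\begin{align}\label{6.1}
\re z\le\beta_0,\qquad\|u\|=1,\qquad\|(P-z)u\|\to0,\qquad\ell_c(u)\to0\quad(c\in\Cr).
\end{align}
In the coordinates of Section \ref{s4}, let $v_{c,h}(y)=h^{m/4}u(\sqrt h\,y)$, where only the coefficients of $u$ are rescaled.

\begin{lemma}\label{t6.1}
Along a subsequence, $z_h$ converges to some $z_0\in{\bf C}$ and each $v_{c,h}$ converges in $L^2_{\rm loc}$ to some $v_c$. Moreover $\sum_c\|v_c\|^2=1$.
\end{lemma}

{\it Proof}. In the elliptic case, put ${\cal Q}(u)=h\|\nabla u\|^2+h^{-1}\||df|u\|^2$. By (\ref{5.1}),
$$\re(Pu,u)\ge\tfrac18{\cal Q}(u)-C,\qquad|{\rm Im}\,(Pu,u)|\le C({\cal Q}(u)+1).$$
So ${\cal Q}(u)$ and $z$ are bounded. The mass of $u$ at distance more than $T\sqrt h$ from $\Cr$ is then $O(T^{-2})$, and the $v_{c,h}$ are bounded in $H^1_{\rm loc}$. This proves the lemma in that case.

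In the hypoelliptic case, put $\hat p=p/\sqrt h$ and $F=dV/\sqrt h$. We write $[\xi]=(1+|\xi|^2)^{1/2}$. By (\ref{5.5}) with $\rho=1$, $\re z$ is bounded and
\begin{align}\label{6.2}
h\|\nabla^vu\|^2+\big\||\hat p|u\big\|^2\le C .
\end{align}
To localize in $q$, we use a bounded multiplier of the type familiar in hypocoercivity (cf. \cite{HN,HHS1}),
$$\Phi=-\frac{\hat p\cdot F}{[\hat p]\,[F]},\qquad|\Phi|\le1,\qquad|\nabla^v\Phi|\le Ch^{-1/2}.$$
By (\ref{5.4}),
\begin{align*}
\re\big((P-z)u,\Phi u\big)={}&\frac12\int(Y\Phi)|u|^2dv+\gamma h\,\re\big(\nabla^vu,\nabla^v(\Phi u)\big)\\
&+\frac\gamma4\int\Phi|\hat p|^2|u|^2dv+\re(Mu,\Phi u)-\re z\int\Phi|u|^2dv .
\end{align*}
By (\ref{6.1}) and (\ref{6.2}), the left hand side and the last four terms are bounded. Hence so is $\int(Y\Phi)|u|^2dv$.

Along $Y$, the covariant derivative of $\hat p$ is $-F$, and that of $F$ is $O(|\hat p|)$. Therefore
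$$Y\Phi=\frac{|F|^2[\hat p]^2-(\hat p\cdot F)^2}{[\hat p]^3[F]}+O(|\hat p|)\ \ge\ \frac{|F|^2}{[\hat p]^3[F]}-C|\hat p| .$$
With (\ref{6.2}), this gives
\begin{align}\label{6.3}
\int\frac{|F|^2}{[\hat p]^3[F]}\,|u|^2\,dv\le C .
\end{align}
For $T\ge1$, the mass of $u$ on $\{|\hat p|>T\}$ is $O(T^{-2})$ by (\ref{6.2}). Its mass on $\{|\hat p|\le T,\ |F|>T^4\}$ is $O(T^{-1})$ by (\ref{6.3}). Since $V$ is Morse, all but $O(T^{-1})$ of the mass lies within distance $CT^4\sqrt h$ of $\Cr$.

In the rescaled variables, $\partial_s+P-\re z$ is an operator (\ref{5.6}), with uniform bounds on every fixed ball. Here we use the frame $(dq,\theta)$, which tends to the coordinate frame in $C^\infty_{\rm loc}$. Let $\tau={\rm Im}\,z$ and apply (\ref{5.7}), with $t=0$, to $e^{-i\tau s}v_{c,h}$. For every ball $B$ we get
$$\|v_{c,h}\|_{H^\sigma(B)}+|\tau|^\sigma\|v_{c,h}\|_{L^2(B)}\le C_B .$$
Together with the concentration of the mass, this bounds $\tau$ and gives the asserted convergence. Q.E.D.

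\medskip
The coefficients of the rescaled operator $P$ converge in $C^\infty_{\rm loc}$ to those of $P_c=e^{-f_c/2}L_ce^{f_c/2}$. So $(P_c-z_0)v_c=0$ as a tempered distribution. By (\ref{4.2}), the forms in $e^{-f_c/2}{\cal P}'$ are of Schwartz class. Testing against them gives
\begin{align}\label{6.4}
\int_{{\bf R}^m}A\big(e^{-f_c/2}\omega,v_c\big)\,dy=0
\end{align}
for every $\omega\in(L_c'-z_0){\cal P}'$.

By (\ref{4.5}), the rescaling of $u_c'/\|u_c'\|$ converges in $L^2$ to a nonzero multiple of $e^{-f_c/2}\psi'$. As $\ell_c(u)\to0$, (\ref{6.4}) also holds for $\omega=\psi'$.

Since $\re z_0<\beta_c$, Lemma \ref{t4.1} shows that $(L_c'-z_0){\cal P}'+{\bf C}\psi'={\cal P}'$. Polynomial multiples of a Gaussian are dense in $L^2$, and $A$ is nondegenerate. So every $v_c$ vanishes, which contradicts Lemma \ref{t6.1}. Q.E.D.

\section{Bar codes and the Hodge theorem}\label{s7}

In this last section we make Theorem \ref{t3.1} explicit for distinct critical values, and then discuss the kernel of $L$.

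\subsection{\normalsize The Eyring-Kramers formula}

Assume that $f$ takes distinct values on $\Cr$. Let $\partial_*$ be the boundary operator of the rational Thom-Smale chain complex, which is dual to $\partial$.

We recall Barannikov's normal form \cite{Ba}, as used in \cite{LNV1}. There is a basis $(\bar c)_{c\in\Cr}$, in which $\bar c-c$ is a combination of critical points of the same index and lower value, with the following property. There are disjoint pairs $(x,y)$, with $k_y=k_x+1$ and $f(x)<f(y)$, such that
\begin{align}\label{7.1}
\partial_*\bar y=\kappa(x,y)\,\bar x,\qquad\kappa(x,y)\in{\bf Q}^*,
\end{align}
while $\partial_*\bar c=0$ if $c$ is not the second member of a pair. The intervals $[f(x),f(y))$ are the finite bars of the persistent homology of $f|_Q$.

\begin{thm}\label{t7.1}
In both cases, for small $h$, each pair $(x,y)$ gives one eigenvalue of $L$ in degree $k_x$ and one in degree $k_y$, with an asymptotic expansion
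\begin{align}\label{7.2}
\lambda\sim\frac{\kappa(x,y)^2}{2\pi}\,\frac{D_y}{D_x}\left|\frac{\det H_x}{\det H_y}\right|^{1/2}e^{-(f(y)-f(x))/h}\Big(1+\sum_{j\ge1}b_j(x,y)\,h^j\Big).
\end{align}
These are all the nonzero eigenvalues with real part at most $\beta_0$.
\end{thm}

{\it Proof}. For the norm dual to $\|\ \|_w$, the chains $w_c^{1/2}c$ are orthonormal. By (\ref{3.1}), the map $w_c^{1/2}c\mapsto w_c^{1/2}\bar c$ is $1+O(e^{-\epsilon/h})$ for some $\epsilon>0$. Multiplication by such a map changes singular values by factors $1+O(e^{-\epsilon/h})$. So by (\ref{7.1}), up to such factors, the nonzero singular values of $\partial$ on $C^k$ are
$$|\kappa(x,y)|\,(w_y/w_x)^{1/2},\qquad k_x=k .$$
Now apply Theorem \ref{t3.1}. Q.E.D.

\medskip
With (\ref{2.8}), this proves (\ref{1.1}). In the elliptic case with $A$ symmetric, the leading term is the formula of \cite{LNV1}.

\begin{Rem}\label{t7.2}
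Let $Q={\bf RP}^2$ with the round metric, and $V=\frac12\sum a_ix_i^2$ with $a_0<a_1<a_2$. There is one finite bar. It joins the critical points of indices $1$ and $2$, and $|\kappa|=2$. Put $\mu(t)=\frac12(\sqrt{\gamma^2+4t}-\gamma)$. The hypoelliptic Laplacian has no nonzero small eigenvalue on functions. In degrees $1$ and $2$ it has the eigenvalue
$$\frac2\pi\,\frac{\mu(a_2-a_0)\,\mu(a_2-a_1)}{\mu(a_1-a_0)}\Big(\frac{a_1-a_0}{a_2-a_0}\Big)^{1/2}e^{-(a_2-a_1)/2h}\big(1+O(h)\big).$$
\end{Rem}

\subsection{\normalsize On the Hodge theorem}

We now drop the assumption on the critical values.

\begin{cor}\label{t7.3}
In both cases, for small $h$, the generalized kernel of $L$ consists of closed forms, and restriction to $Q$ identifies it with $H^*(Q,{\bf C})$.
\end{cor}

{\it Proof}. The generalized kernel ${\cal E}_0$ is a subcomplex of ${\cal E}$. On the sum of the other generalized eigenspaces in ${\cal E}$, the operator $h\delta L^{-1}$ is a contracting homotopy. So $I$ identifies the cohomology of ${\cal E}_0$ with $H^*(Q,{\bf C})$. By (\ref{3.2}), $\dim{\cal E}_0=\dim H^*(Q,{\bf C})$, so $d=0$ on ${\cal E}_0$. Q.E.D.

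\medskip
Bismut and Lebeau \cite{BL} proved that, at a fixed temperature, the hypoelliptic Hodge theorem holds for large friction, and outside a discrete set of frictions. The next result shows that this set can be infinite. We know of no earlier example in which it is nonempty.

\begin{prop}\label{t7.4}
Let $Q$ be a closed oriented surface of curvature $-1$, and let $V=0$. There is a sequence of positive numbers $t_j\to0$ with the following property. If $\gamma^2=t_jh$, there is a one-form $u\in e^{f/2h}{\cal S}$ with $Lu=0$ and $du\ne0$.
\end{prop}

{\it Proof}. Formula (\ref{5.3}) does not require $V$ to be Morse. Let $J$ be the rotation by a right angle, and put $\alpha=Jp\cdot dq$, $\beta=Jp\cdot\theta$. These forms are parallel along $Y$. By (\ref{5.2}), ${\cal J}\alpha=\beta$ and ${\cal J}\beta=|p|^2\alpha$.

Let $\varrho=|p|/\sqrt h$. For functions $a,b$ of $\varrho$, (\ref{5.3}) gives
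$$L(a\alpha+b\beta)=\big(\gamma{\cal O}a-h\varrho^2b\big)\alpha+\big(\gamma({\cal O}+1)b-a\big)\beta ,$$
where
$${\cal O}=-\partial_\varrho^2-\frac3\varrho\,\partial_\varrho+\varrho\,\partial_\varrho+1 .$$
The operator ${\cal O}$ is self-adjoint on the radial functions in $L^2({\bf R}^4,e^{-\varrho^2/2})$. It is conjugate to a harmonic oscillator, and ${\cal O}\ge1$. In particular, $\varrho^2$ maps the domain of ${\cal O}^{l+1}$ continuously to that of ${\cal O}^l$ for all $l\ge0$.

Put $\Theta={\cal O}({\cal O}+1)$. Then $\Theta^{-1/2}\varrho^2\Theta^{-1/2}$ is compact, positive and injective. Let $t_j\to0$ be its eigenvalues. For each $j$ there is $b\ne0$ in the domain of ${\cal O}$ with $t_j\Theta b=\varrho^2b$. By induction $b$ lies in the domain of every power of ${\cal O}$, so $e^{-\varrho^2/4}b$ is of Schwartz class.

Set $a=\gamma({\cal O}+1)b$ and $u=a\alpha+b\beta$. Then $u\in e^{f/2h}{\cal S}$, and $Lu=0$ when $\gamma^2=t_jh$. The restriction of $u$ to a fibre is $b|p|^2d\vartheta$, where $\vartheta$ is the polar angle. If it were closed, $b|p|^2$ would be constant, hence zero. Thus $du\neq0$. Q.E.D.

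\end{document}
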